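\documentclass{article}
\usepackage[left=1.25in,right=1.25in,top=1.2in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\operatorname{Diff}_0(M)}
\newcommand{\Vect}{\mathfrak{X}(M)}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\xc}[1]{\vspace{.1cm}\noindent{\em #1} }

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\title{A Solovay--Kitaev Theorem for \\ Diffeomorphism Groups of Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if finitely many diffeomorphisms of a closed, connected $n$-manifold $M$ generate a dense subgroup of $\Diff$, then words of length $\epsilon^{-n/(r-k)-o(1)}$ in them approximate all members of a $\rC^r$-bounded set to within $\epsilon$ in the $\rC^k$-norm, for $r\geq2$ and $k<r$. The exponent is optimal. We also show that generating a dense subgroup is an open condition, and that two diffeomorphisms suffice on every $M$.
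\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $M$ be a closed, connected, smooth manifold of dimension $n\geq1$, and let $\Diff$ be the identity component of its group of smooth diffeomorphisms, with the $\rC^\infty$-topology. A subset of $\Diff$ is a {\it topological generating set} if the subgroup it generates is dense. We prove that every finite topological generating set approximates diffeomorphisms with the best exponent that counting allows, and that it remains a topological generating set when its elements are perturbed.

To state the results, embed $M$ in some $\R^m$ and give it the induced metric. For $F:M\to\R^m$, let $\|F\|_k:=\max_{0\le i\le k}\sup_M\|\nabla^iF\|$, where covariant derivatives are measured in the operator norm. This applies to the space $\Vect$ of smooth vector fields, and to diffeomorphisms, for which we put $d_k(f,g):=\|f-g\|_k$. For $S\subseteq\Diff$, let $S[\ell]$ be the set of {\it words of length at most $\ell$} in $S$, i.e., of products of at most $\ell$ elements of $S\cup S^{-1}$. For $\mathcal B\subseteq\Diff$, let $\ell_S(\mathcal B,k,\epsilon)$ be the least $\ell$ such that each $f\in\mathcal B$ satisfies $d_k(f,\gamma)\le\epsilon$ for some $\gamma\in S[\ell]$. Finally, let
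$$
\mathcal B_r(R):=\{f\in\Diff\mid \|f\|_r\le R \mbox{ and } \|f^{-1}\|_r\le R\}.
$$

Our first result determines the rate of approximation:

\begin{mainthm}\label{thm:A}
Let $S$ be any finite topological generating set of $\Diff$. Let $k\geq0$ be an integer and $\eta>0$.
\begin{enumerate}
\item For any compact $\mathcal K\subseteq\Diff$, we have $\ell_S(\mathcal K,k,\epsilon)=O(\epsilon^{-\eta})$ as $\epsilon\to0$.
\item For any integer $r\geq\max\{2,k+1\}$ and any $R>\|\id\|_r$, there exist $c,C>0$ such that, for all small $\epsilon>0$,
$$
c\,\epsilon^{-\frac{n}{r-k}}\le \ell_S(\mathcal B_r(R),k,\epsilon)\le C\,\epsilon^{-\frac{n}{r-k}-\eta}.
$$
\end{enumerate}
\end{mainthm}

No analyticity, genericity, or Diophantine condition is imposed on $S$. Our second result says that density is decided by a finite test:

\begin{mainthm}\label{thm:B}
There exist $L_*\in\N$ and finitely many nonempty $\rC^{L_*}$-open sets $O_1,\ldots,O_q\subseteq\Diff$ such that a subgroup of $\Diff$ is dense if and only if it meets every $O_i$. For every $\nu\geq2$, the $\nu$-tuples that topologically generate $\Diff$ form a nonempty $\rC^{L_*}$-open set, which contains tuples arbitrarily $\rC^\infty$-close to $(\id,\ldots,\id)$.
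\end{mainthm}

In particular, a $\rC^{L_*}$-dense subgroup is $\rC^\infty$-dense, and every dense subgroup contains a dense subgroup with $q$ generators.

Earlier work has concentrated on the existence of generators. Jiang and Chen~\cite{JCa} have shown that the algebraic vector fields on a real, connected, semi-simple matrix group $G$ are generated by three complete ones, whose flows generate a dense subgroup of $\operatorname{Diff}_0(G)$. For compact homogeneous spaces, they have obtained two flows, or three diffeomorphisms~\cite{JCb}. Lukatskii proved that $\Diff$ always has a finite topological generating set, and that two diffeomorphisms suffice for spheres, real projective spaces, and tori; see the account in~\cite[Section~1]{JCb}, and also~\cite{Akhmedov}. Cai~\cite{Cai} has constructed a finite ``vocabulary'' of maps of $\R^n$ with the universal approximation property. To our knowledge, neither the rate nor the openness stated above was known for any $M$.

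Both theorems have finite-dimensional models. The Solovay--Kitaev theorem~\cite{Kitaev,DN} says that every finite topological generating set of $\mathrm{SU}(N)$ achieves accuracy $\epsilon$ with words of polylogarithmic length. Openness of topological generation in semi-simple Lie groups goes back to Kuranishi~\cite{Kuranishi}; see also~\cite{BG}. These results rest on iterated commutators of elements near the identity. The same device has been used for analytic diffeomorphisms by Ghys~\cite{Ghys}, and it has been combined with contractions by Loray and Rebelo~\cite{LR} to find local flows in closures of holomorphic pseudogroups.

For smooth diffeomorphisms, each commutator costs a derivative, and the errors have infinitely many components. We correct the errors by conjugating with a fixed finite family of local contractions. We then recover the lost derivatives by a smoothing operator which is itself realized by a word in the generators. The use of smoothing and interpolation follows the Nash--Moser method~\cite{Hamilton,Hormander}.

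The theorems have a consequence in geometric control theory. Given $W_1,\ldots,W_\nu\in\Vect$, consider the system
\begin{equation}\label{eq:control}
\dot x(t)=\sum_{i=1}^\nu u_i(t)W_i(x(t)).
\end{equation}
We call it {\it approximately controllable} on $\Diff$ if the flows $e^{tW_i}$, $t\in\R$, generate a dense subgroup. Sufficient conditions and examples are given in~\cite{AS,AK,JCa,JCb}. Such controllability turns out to survive sampling and to come with a bound on its cost:

\begin{maincor}\label{cor:C}
Suppose that system~\eqref{eq:control} is approximately controllable on $\Diff$. Then, for every sufficiently small $\Delta>0$, the maps $e^{\Delta W_1},\ldots,e^{\Delta W_\nu}$ topologically generate $\Diff$. For each such $\Delta$, and $k,r,R,\eta$ as in Theorem~\ref{thm:A}, every $f\in\mathcal B_r(R)$ can be reached to within $\epsilon$ in $d_k$ in time $O(\epsilon^{-n/(r-k)-\eta})$. The control can be chosen to switch only at multiples of $\Delta$, with one component equal to $\pm1$ and the others zero at each time.
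\end{maincor}

Section~\ref{sec:products} collects estimates for products of diffeomorphisms. Section~\ref{sec:small}, the core of the paper, constructs short words that approximate a given vector field at every small scale. Section~\ref{sec:compact} uses them to approximate compact families, and Section~\ref{sec:two} constructs two generating flows. The results above are proved in Section~\ref{sec:proofs}.

\section{Products of diffeomorphisms}\label{sec:products}

We write $fg$ for $f\circ g$, and $h_*X$ for the push-forward of $X$. For $\|X\|_1$ small, let $E(X)(x):=\exp_xX(x)$. The map $E$ is a chart onto a $\rC^1$-neighborhood of $\id$ in $\Diff$. For $f$ in this neighborhood, let
$$
v(f):=E^{-1}(f)\quad\mbox{and}\quad |f|_k:=\|v(f)\|_k.
$$
We use the following standard estimates (see~\cite[Appendix~A]{Hormander} and~\cite[Section~II.2]{Hamilton}). For $k\geq1$, $0\le i\le k$, and $g\in\Diff$,
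\begin{align}
\|F\|_i&\le C\|F\|_0^{1-i/k}\|F\|_k^{i/k},\label{eq:interp}\\
\|F\circ g\|_k&\le C\big(\|F\|_k\|g\|_1^k+\|F\|_1\|g\|_k\big).\label{eq:comp}
\end{align}
Moreover, if the chart is small enough, then $|f|_k$, $|f^{-1}|_k$, and $d_k(f,\id)$ are comparable on it, with constants depending only on $k$. Here and below, all constants may depend on $M$.

\begin{lemma}\label{lem:calc}
There exists $c_0>0$ such that the following hold for all $k\geq1$, with $C$ depending only on $k$ and, where it appears, on $B$.
\begin{enumerate}
\item If $\sum_i|f_i|_1\le c_0$, then $|f_1\cdots f_N|_k\le C\sum_i|f_i|_k$. If $\sigma:=\sum_i|f_i|_{k+2}\le c_0$, then
$$\Big\|v(f_1\cdots f_N)-\sum_iv(f_i)\Big\|_k\le C\sigma^2.$$
\item If $\sum_i(|f_i|_{k+1}+|g_i|_{k+1})\le B$, then $d_k(f_1\cdots f_N,g_1\cdots g_N)\le C\sum_id_k(f_i,g_i)$.
\item If $|f|_{k+2}\le c_0$, then $d_k(f,e^{v(f)})\le C|f|_{k+2}^2$. If $|f|_{k+3},|g|_{k+3}\le\delta\le c_0$, then
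$$\|v(g^{-1}f^{-1}gf)-[v(f),v(g)]\|_k\le C\delta^3.$$
\item Let $\|h^{\pm1}\|_{k+2}\le R$, with $R\geq2$. Then $\|h_*X\|_k\le R^C\|X\|_k$. If $|f|_k\le R^{-C}$, then
$$\|v(hfh^{-1})-h_*v(f)\|_k\le R^C|f|_k^2.$$
\item If $\|h_i\|_k\le B$ and $\|Dh_i\|\le\Lambda$ on $M$, with $\Lambda\geq2$, then $\|h_1\cdots h_j\|_k\le C\Lambda^{kj}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\|g\|_1$ is bounded, then~\eqref{eq:comp} with $F=f-\id$ gives
$$d_k(fg,\id)\le(1+C|f|_1)\,d_k(g,\id)+C|f|_k.$$
For $k=1$, no bound on $g$ is needed. Iterating, first for $k=1$ and then for general $k$, we get $d_k(f_1\cdots f_N,\id)\le C\sum_i|f_i|_k$ whenever $\sum_i|f_i|_1$ is bounded. This proves the first half of item~1. It also bounds the partial products in item~2 in $\rC^{k+1}$, so item~2 follows by exchanging one factor at a time.

For $\|X\|_{k+2},\|Y\|_{k+2}\le1$, the map $(a,b,x)\mapsto\big(v(E(aX)E(bY))-aX-bY\big)(x)$ is bounded in $\rC^{k+2}$ and vanishes when $ab=0$. Hence, its $\rC^k$-norm in $x$ is $O(|ab|)$. Multiplying $f_1\cdots f_{i-1}$ by $f_i$ therefore adds an error $O(\sigma|f_i|_{k+2})$, which gives the second half of item~1. Item~3 follows from Taylor's formula in the same way. Indeed, $E(aX)$ and $e^{aX}$ agree to first order in $a$, while the commutator of $E(aX)$ and $E(bY)$ is trivial when $ab=0$ and has mixed derivative $[X,Y]$ at the origin.

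For item~4, the first bound is the chain rule. Extend $h$ to $\R^m$ with $\rC^{k+2}$-norm $O(R)$. Since $f-\id-v(f)$ is quadratically small, Taylor's formula gives $\|hf-h-Dh\cdot v(f)\|_k\le CR|f|_k^2$. Now compose with $h^{-1}$ using~\eqref{eq:comp}, and pass back to the chart, which adds another quadratic error.

Item~5 is clear for $k=1$. For $k\geq2$, let $b_j$ be the supremum of the $k$th derivatives of products of length $j$. The chain rule and induction on $k$ give $b_{j+1}\le\Lambda b_j+C\Lambda^{kj}$, so $b_j=O(\Lambda^{kj})$.
\end{proof}

The formula $\phi_*Z=(D\phi\cdot Z)\circ\phi^{-1}$ also shows that, if $|\phi|_{k+2},|\psi|_{k+2}\le c_0$, then
\begin{equation}\label{eq:push}
\|\phi_*Z-\psi_*Z\|_k\le C\,d_{k+1}(\phi,\psi)\,\|Z\|_{k+1}.
\end{equation}

\section{Short words at all small scales}\label{sec:small}

This section is devoted to the following theorem:

\begin{theorem}\label{thm:small}
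There exist $L_*\in\N$ and nonempty $\rC^{L_*}$-open sets $O_1,\ldots,O_q\subseteq\Diff$ with the following property. Let $S$ be a finite set that meets every $O_i$, and let $X\in\Vect$, $k\in\N$, and $\eta,\epsilon>0$. Then, for every sufficiently small $t>0$, there exists $\gamma\in S[t^{-\eta}]$ such that $\|v(\gamma)-tX\|_k\le\epsilon t$.
\end{theorem}

We first introduce the contractions. Fix $\iota>0$ less than a third of the injectivity radius. For $x\in M$, take the vector field $-(\log2)\,y$ in normal coordinates $y$ at $x$, cut it off radially in the shell $\iota<|y|<2\iota$, and let $b_x$ be its time-one map. Then $b_x(y)=y/2$ for $|y|\le\iota$, and $\{b_x\mid x\in M\}$ is compact in $\Diff$.

Taking finitely many of the maps $b_x^2$, we find a smooth partition of unity $\chi_1,\ldots,\chi_p$, a number $\Lambda\geq p\geq2$, and a tuple $h=(h_1,\ldots,h_p)$ in $\Diff$ such that
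\begin{equation}\label{eq:contracting}
\|Dh_i(x)\|<\tfrac12\ \mbox{ whenever } h_i(x)\in\supp\chi_i,\qquad \|D(h_i^{\pm1})\|<\Lambda\ \mbox{ on } M.
\end{equation}
We fix the $\chi_i$ and $\Lambda$, and call any tuple satisfying~\eqref{eq:contracting} {\it contracting}. This is a $\rC^1$-open condition. Let $\mu_r:=7\Lambda2^{-r}$.

A set $\Sigma\subseteq\Diff$ is an {\it $(r,\theta)$-net at scale $\tau$} if, for every $Y\in\Vect$ with $\|Y\|_r\le\tau$, there exists $f\in\Sigma$ with $|f|_r\le2\tau$ and $\|v(f)-Y\|_0\le\theta\tau$. The next result turns the fixed relative accuracy $\theta$ into a much better one.

\begin{proposition}\label{prop:correct}
For each $k\in\N$, there exists $a_k\geq1$ with the following property. Given $r\geq k+3$ with $\mu_r<1$, and $H>0$, there are constants $\theta(r,H)>0$ and $C$ such that, whenever
\begin{itemize}
\item $h$ is contracting and $\|h_i^{\pm1}\|_{r+1}\le H$,
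\item $j\in\N$ and $\tau>0$ satisfy $C\Lambda^{a_kj}\tau\le1$, and
\item $\Sigma$ is an $(r,\theta(r,H))$-net at each of the scales $\mu_r^i\tau$, for $0\le i<j$,
\end{itemize}
every $Y$ with $\|Y\|_r\le\tau$ admits a word $g$ of length at most $2j\Lambda^j$ in $\Sigma\cup\{h_1,\ldots,h_p\}$ with
\begin{align}
\|v(g)-Y\|_k&\le C\Lambda^{a_kj}(\mu_r^j+\tau)\tau,\label{eq:correct-low}\\
|g|_l&\le C_l\Lambda^{3lj}\Big(1+\sup_{f\in\Sigma}|f|_l\Big)\quad\mbox{for all } l\in\N.\label{eq:correct-high}
\end{align}
The constant $C_l$ depends only on $l$ and on a bound for the $\|h_i^{\pm1}\|_l$.
\end{proposition}

\begin{proof}
Let $T_iZ:=(h_i^{-1})_*(\chi_iZ)$, so that $Z=\sum_i(h_i)_*T_iZ$. The only term of $\nabla^r(T_iZ)$ that contains $r$ derivatives of $Z$ has norm at most $(\chi_i\circ h_i)\Lambda\|Dh_i\|^r\|Z\|_r$. By~\eqref{eq:contracting} and~\eqref{eq:interp}, we obtain an inequality of Lasota--Yorke type:
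$$
\|T_iZ\|_r\le\Lambda2^{-r}\|Z\|_r+C\|Z\|_{r-1}\le2\Lambda2^{-r}\|Z\|_r+C'\|Z\|_0,
$$
where $C'$ depends on $r$ and $H$. Set $\theta(r,H):=\Lambda2^{-r}/C'$.

For strings $w$ over $\{1,\ldots,p\}$ of length $|w|\le j$, we define vector fields $Y_w$ with $\|Y_w\|_r\le\mu_r^{|w|}\tau$, starting from $Y_\emptyset:=Y$. If $|w|<j$, let $f_w\in\Sigma$ be given by the net property for $Y_w$ at scale $\mu_r^{|w|}\tau$, and put $Y_{wi}:=T_i(Y_w-v(f_w))$. The inequality above gives the required bound for $Y_{wi}$. With $h_\emptyset:=\id$ and $h_{wi}:=h_wh_i$, we then have
\begin{equation}\label{eq:tree}
Y=\sum_{|w|<j}(h_w)_*v(f_w)+\sum_{|w|=j}(h_w)_*Y_w.
\end{equation}
Let $g:=\prod_{|w|<j}h_wf_wh_w^{-1}$, in any order.

Each sum in~\eqref{eq:tree} has at most $\Lambda^j$ terms, and $\|h_w^{\pm1}\|_{k+4}\le C\Lambda^{(k+4)j}$ by Lemma~\ref{lem:calc}(5). By Lemma~\ref{lem:calc}(4), there is an exponent $a$, depending only on $k$, such that the second sum has $\rC^k$-norm at most $C\Lambda^{aj}\mu_r^j\tau$, and
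$$
\sum_{|w|<j}|h_wf_wh_w^{-1}|_{k+2}\le C\Lambda^{aj}\tau,\qquad
\sum_{|w|<j}\|v(h_wf_wh_w^{-1})-(h_w)_*v(f_w)\|_k\le C\Lambda^{aj}\tau^2,
$$
provided that $C\Lambda^{aj}\tau\le1$. Lemma~\ref{lem:calc}(1) now gives~\eqref{eq:correct-low} with $a_k:=2a$. Finally, Lemma~\ref{lem:calc}(5) and two applications of~\eqref{eq:comp} give $\|h_wf_wh_w^{-1}\|_l\le C_l\Lambda^{2lj}(1+|f_w|_l)$. Hence,~\eqref{eq:correct-high} follows from Lemma~\ref{lem:calc}(1).
\end{proof}

We now fix some data that depend only on $M$. Choose $r_0\geq4$ such that $\mu:=\mu_{r_0}\le\Lambda^{-a_1-1}$, and let $K:=r_0+5$. Fix a contracting tuple $h^0$ and a number $H_0>\max_i\|(h_i^0)^{\pm1}\|_{r_0+1}$. A contracting tuple $h$ is {\it admissible} if $\|h_i^{\pm1}\|_{r_0+1}<H_0$ for all $i$. Let $\theta_0:=\theta(r_0,H_0)$.

By the Arzel\`a--Ascoli theorem, the ball $\{Z\in\Vect\mid\|Z\|_{r_0}\le1\}$ has a finite subset $\mathcal N$ that is $\theta_0/2$-dense in it for $\|\cdot\|_0$. Every smooth vector field is a finite sum of Lie brackets. This follows from a partition of unity and the local identity
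\begin{equation}\label{eq:perfect}
2\zeta\partial_i=[\partial_i,y_i\zeta\partial_i]-[y_i\partial_i,\zeta\partial_i].
\end{equation}
Let $Y_1,\ldots,Y_m\in\Vect$ be the tangential projections of the standard basis vectors of $\R^m$. Fix a finite set $\mathcal X\subseteq\Vect$ containing the $Y_i$, such that each element of $\mathcal N$ is a sum of brackets of pairs of elements of $\mathcal X$. We call $f$ a {\it gate for $W\in\mathcal X$ at scale $u$} if
$$\|v(f)-uW\|_K\le\theta_1u,$$
where $\theta_1$ is fixed by the next lemma.

\begin{lemma}\label{lem:net}
There exists $\theta_1\in(0,\frac1{4m})$ such that the following holds for all small $u$. Given a gate at scale $u$ for each $W\in\mathcal X$, there is an $(r_0,\theta_0)$-net at scale $u^2$ consisting of words of bounded length in these gates.
\end{lemma}

\begin{proof}
For $Z\in\mathcal N$, replace each bracket in the expression for $Z$ by the commutator of the corresponding gates, and let $f$ be the product of these commutators. By Lemma~\ref{lem:calc}(3) at order $r_0+2$ and Lemma~\ref{lem:calc}(1), $\|v(f)-u^2Z\|_{r_0}\le C(\theta_1+u)u^2$. It suffices to have $C(\theta_1+u)\le\min\{1,\theta_0/2\}$.
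\end{proof}

We next construct the smoothing operator. Fix a smooth probability density $\rho$ with compact support in $(0,1)^m$.

\begin{lemma}\label{lem:smooth}
For each $k\in\N$, there exist $e_k,C,c>0$ with the following property. Let $0<s\le1$, and let $Y_i'\in\Vect$ satisfy $\|Y_i'-Y_i\|_0\le\frac1{4m}$ and $s\|Y_i'\|_{k+4}\le c$. Put
$$
\phi_\sigma:=e^{\sigma_1sY_1'}\cdots e^{\sigma_msY_m'}\quad\mbox{and}\quad \mathcal AZ:=\int\rho(\sigma)\,(\phi_\sigma)_*Z\,d\sigma.
$$
Then, $\|\mathcal AZ\|_k\le Cs^{-e_k}\|Z\|_0$ and $\|\mathcal AZ-Z\|_k\le Cs\max_i\|Y_i'\|_{k+4}\|Z\|_{k+1}$.
\end{lemma}

\begin{proof}
The second bound follows from~\eqref{eq:push}. For the first, note that the maps $(\sigma,x)\mapsto\phi_\sigma^{\pm1}(x)$ are uniformly bounded in $\rC^{k+4}$. Let $\Psi(\sigma,x):=\phi_\sigma^{-1}(x)$. Then $\partial_{\sigma_i}\Psi=-s\,(P_*Y_i')\circ\Psi$, where $P$ is a product of flows with $|P|_1=O(c)$. For $c$ small, $\|P_*Y_i'-Y_i\|_0\le\frac1{2m}$. Hence, $J:=\partial_\sigma\Psi$ maps $\R^m$ onto the tangent space, and its $n$ singular values are at least $s/2$.

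In local coordinates, $\partial_x\Psi=J\beta$ with $\beta:=J^\top(JJ^\top)^{-1}\partial_x\Psi$. By Cramer's rule, the derivatives of $\beta$ of order at most $k$ are $O(s^{-2n(k+1)})$. We have $\mathcal AZ(x)=\int G(\sigma,x)Z(\Psi(\sigma,x))\,d\sigma$, where the matrix $G$ is bounded in $\rC^k$ and compactly supported in $\sigma$. Integration by parts gives
$$
\partial_{x_a}\int G\,(Z\circ\Psi)\,d\sigma=\int\Big(\partial_{x_a}G-\sum_i\partial_{\sigma_i}(\beta_{ia}G)\Big)(Z\circ\Psi)\,d\sigma.
$$
Applying this up to $k$ times yields the first bound, with $e_k=2nk(k+1)$.
\end{proof}

The following proposition is the inductive step. It uses gates at scales much larger than $t$ to produce a word at scale $t$, with no loss of derivatives.

\begin{proposition}\label{prop:step}
Let $k\geq K$ and $\alpha\in(0,1)$. There exist $\kappa\in(0,\frac14)$ and $L_0\geq k$ such that, for all integers $L\geq L_0$, all $X\in\Vect$, and all $H,\epsilon>0$, there is $t_1>0$ with the following property.

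Let $0<t\le t_1$, and let $h$ be admissible with $\|h_i^{\pm1}\|_L\le H$. For all $W\in\mathcal X$ and $u\in[t^{2/3},t^\kappa]$, let $\gamma_{W,u}$ be a gate for $W$ at scale $u$ with $|\gamma_{W,u}|_L\le1/u$. Put $B_l:=1+\sup_{W,u}|\gamma_{W,u}|_l$. Then, there is a word $\gamma$ of length at most $t^{-\alpha}$ in these gates and the $h_i$ such that
\begin{equation}\label{eq:step}
\|v(\gamma)-tX\|_k\le\epsilon t\quad\mbox{and}\quad|\gamma|_l\le C_l\,t^{-\frac{l}{5L}}B_l\ \mbox{ for all } l\geq L.
\end{equation}
The constant $C_l$ depends only on $l$ and on a bound for the $\|h_i^{\pm1}\|_l$.
\end{proposition}

\begin{proof}
Let $k':=k+4$. Choose first $\kappa>0$, and then $L_0$, such that
\begin{equation}\label{eq:parameters}
(m+2)\kappa\le\min\Big\{\frac1{30},\frac\alpha2\Big\},\quad 54k'e_k\kappa<1,\quad
L_0>\max\Big\{\frac{5k'}\kappa,\frac2\alpha,a_1+1,\log_\Lambda\frac1\mu\Big\}.
\end{equation}
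All estimates below are for $t\to0$, and are uniform in $h$ and in the gates. Set
$$
u:=t^\kappa,\quad s:=u^{3k'/L},\quad Q:=\lceil u^{-m-1}\rceil,\quad\tau:=\frac tQ,\quad j:=\Big\lfloor\frac{\log_\Lambda(1/t)}{18L}\Big\rfloor.
$$

\xc{Step 1: Accuracy in a low norm.}
Let $\tau':=\tau\max\{1,\|X\|_{r_0}\}$. We have $\tau\geq\frac12t^{31/30}$ and $\mu^j\geq t^{1/18}$. Thus, the square roots of the numbers $\mu^i\tau'$, for $0\le i<j$, lie in $[t^{2/3},t^\kappa]$. Lemma~\ref{lem:net} supplies nets at all the scales $\mu^i\tau'$, whose elements satisfy $|f|_l\le C_lB_l$ by Lemma~\ref{lem:calc}(1).

Apply Proposition~\ref{prop:correct}, at order $1$ and with $r=r_0$, to the vector field $\tau X$ at scale $\tau'$. We obtain a word $g$ of length $O(j\Lambda^j)$ in the gates and the $h_i$. Let $Z:=v(g)/\tau$. Since $\Lambda^{a_1}\mu\le\Lambda^{-1}$ and $\Lambda^{(a_1+1)j}\tau'\to0$, we have
\begin{equation}\label{eq:g}
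\|Z-X\|_1\le Ct^{\frac1{18L}}\quad\mbox{and}\quad|g|_l\le C_l\,t^{-\frac l{6L}}B_l.
\end{equation}
As $B_L\le2t^{-2/3}$, it follows that $\|Z\|_L\le Ct^{-2}$. By~\eqref{eq:interp},
\begin{equation}\label{eq:Z}
\|Z\|_{k'}\le Ct^{-2k'/L}.
\end{equation}

\xc{Step 2: Recovery of derivatives.}
Let $y_i:=\gamma_{Y_i,u}$ and $Y_i':=v(y_i)/u$. Then $\|Y_i'-Y_i\|_0\le\theta_1$ and $\|Y_i'\|_L\le u^{-2}$. By~\eqref{eq:interp},
\begin{equation}\label{eq:frame}
s\|Y_i'\|_{k'}\le Cu^{k'/L}\to0.
\end{equation}
Let $\mathcal A$ be the operator of Lemma~\ref{lem:smooth} for these $s$ and $Y_i'$. By~\eqref{eq:g},~\eqref{eq:frame}, and~\eqref{eq:parameters},
\begin{equation}\label{eq:AZ}
\|\mathcal AZ-X\|_k\le\|\mathcal A(Z-X)\|_k+\|\mathcal AX-X\|_k\le Ct^{(1/18-3k'e_k\kappa)/L}+o(1)=o(1).
\end{equation}

\xc{Step 3: Discretization of $\mathcal A$.}
Cover $[0,1]^m$ by $O(u^{-m})$ cubes of the grid $(u/s)\mathbb Z^m$. Move the $\rho$-mass of each cube to its lowest corner. Then round the masses to multiples of $1/Q$, changing each by at most $1/Q$ and keeping their sum equal to~$1$. The rounding moves a total mass $O(u)$. We thus obtain grid points $\sigma^1,\ldots,\sigma^Q\in[0,1]^m$, with repetitions, such that
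$$
\Big\|\int\rho F\,d\sigma-\frac1Q\sum_{a=1}^QF(\sigma^a)\Big\|\le C\,\frac us\operatorname{Lip}(F)
$$
for every Lipschitz map $F$ from $[0,1]^m$ to a Banach space. By~\eqref{eq:push}, the map $F(\sigma):=(\phi_\sigma)_*Z$ has Lipschitz constant $O(\|Z\|_{k+1})$ for the $\rC^k$-norm.

Put $\psi_a:=y_1^{n_1}\cdots y_m^{n_m}$, where $n_i:=s\sigma_i^a/u$ is an integer between $0$ and $s/u$. By~\eqref{eq:frame}, $\sum_in_i|y_i|_{k'}\to0$, so $|\psi_a|_{k'}\to0$. By Lemma~\ref{lem:calc}(3), $d_{k+1}(y_i,e^{uY_i'})\le C(u/s)^2$. Lemma~\ref{lem:calc}(2) then gives $d_{k+1}(\psi_a,\phi_{\sigma^a})\le Cu/s$. Using~\eqref{eq:push} and~\eqref{eq:Z}, we conclude that
\begin{equation}\label{eq:discrete}
\Big\|\frac1Q\sum_{a=1}^Q(\psi_a)_*Z-\mathcal AZ\Big\|_k\le C\,\frac us\,\|Z\|_{k+1}\le Ct^{\kappa-5k'/L}=o(1).
\end{equation}

\xc{Step 4: The word $\gamma$.}
Define $\gamma:=\prod_{a=1}^Q\psi_ag\psi_a^{-1}$. The maps $\psi_a^{\pm1}$ are bounded in $\rC^{k+4}$, and $Q|g|_{k+2}\le Ct^{1-2k'/L}$ by~\eqref{eq:Z}. Items~4 and~1 of Lemma~\ref{lem:calc} therefore give
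$$
\Big\|v(\gamma)-\frac tQ\sum_{a=1}^Q(\psi_a)_*Z\Big\|_k\le Ct^{2-4k'/L}=o(t).
$$
Together with~\eqref{eq:AZ} and~\eqref{eq:discrete}, this proves the first inequality in~\eqref{eq:step}.

For the second, apply the first half of Lemma~\ref{lem:calc}(1) to $\psi_a$, then to the three factors of $\psi_ag\psi_a^{-1}$, and then to the $Q$ factors of $\gamma$. In each case, the sum of the $|\cdot|_1$-norms of the factors tends to zero. For $l\geq L$, we obtain
$$
|\gamma|_l\le C_lQ\big(u^{-1}+t^{-\frac l{6L}}\big)B_l\le C_l\,t^{-\frac1{30}-\frac l{6L}}B_l\le C_l\,t^{-\frac l{5L}}B_l.
$$
Finally, the length of $\gamma$ is at most $Q(2m/u+Cj\Lambda^j)\le Ct^{-\alpha/2-1/L}\le t^{-\alpha}$.
\end{proof}

We can now prove Theorem~\ref{thm:small}.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $\kappa$ and an integer $L=L_*\geq L_0$ from Proposition~\ref{prop:step} for $k=K$ and $\alpha=1/3$. Fix $H>\max_i\|(h_i^0)^{\pm1}\|_L$. Choose $t_0\in(0,1)$ such that, for $W\in\mathcal X$ and $u\le t_0$, the map $f=e^{uW}$ satisfies
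\begin{equation}\label{eq:base}
\|v(f)-uW\|_K<\theta_1u\quad\mbox{and}\quad|f|_L<1/u.
\end{equation}
Let $t_1$ be valid in Proposition~\ref{prop:step} for this $H$, for $\epsilon=\theta_1$, and for all $X\in\mathcal X$. Decrease it so that $t_1^\kappa\le t_0$ and $C_Lt^{-1/5}(1+t^{-2/3})\le1/t$ for $t\le t_1$.

Condition~\eqref{eq:base} is open in $(f,u)$ for the $\rC^L$-topology. By compactness of $[t_1,t_0]$, there are finitely many nonempty $\rC^L$-open sets such that, for each $W\in\mathcal X$ and $u\in[t_1,t_0]$, all elements of one of these sets satisfy~\eqref{eq:base}. Add to this list $\rC^L$-neighborhoods of $h_1^0,\ldots,h_p^0$, so small that every tuple $h$ chosen from them is admissible with $\|h_i^{\pm1}\|_L\le H$. The resulting list is $O_1,\ldots,O_q$.

\xc{Gates at all scales.}
Let $S$ be finite and meet every $O_i$, and fix a tuple $h$ in $S$ as above. We construct gates $\gamma_{W,u}\in S[1/u]$ with $|\gamma_{W,u}|_L\le1/u$, for all $W\in\mathcal X$ and $u\le t_0$. For $u\in[t_1,t_0]$, take them in $S$. Proposition~\ref{prop:step} then extends the family from $[t_1^{(3/2)^i},t_0]$ to $[t_1^{(3/2)^{i+1}},t_0]$, for $i=0,1,\ldots$. Indeed, the new gate at scale $t$ has length at most $t^{-1/3}t^{-2/3}$ in $S$, and the choice of $t_1$ preserves the bound on $|\cdot|_L$.

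For $l\geq L$, let $\omega_l(t):=1+\sup\{|\gamma_{W,u}|_l\mid W\in\mathcal X,\ t\le u\le t_0\}$. Since $S$ is a finite set of smooth maps, $\omega_l(t_1)<\infty$. By~\eqref{eq:step}, $\omega_l(t)\le Ct^{-l/(5L)}\omega_l(t^{2/3})$ for $t<t_1$. Iterating this $O(\log\log(1/t))$ times, we obtain
\begin{equation}\label{eq:omega}
\omega_l(t)\le(\log(1/t))^{O(1)}\,t^{-\frac{3l}{5L}}=o(t^{-l/L}).
\end{equation}

\xc{Improvement of the exponents.}
We now let $L$ vary. Say that a family of gates $\gamma_{W,u}$, defined for all $W\in\mathcal X$ and all small $u$, has {\it type $(L,\beta)$} if its members are words of length $O(u^{-\beta})$ in $S$ and $|\gamma_{W,u}|_l=o(u^{-l/L})$ for each $l\geq L$. By~\eqref{eq:omega}, there is a family of type $(L_*,1)$.

Suppose that a family of type $(L,\beta)$ is given, where $L$ is at least the number $L_0$ associated with $k=K$ and some $\alpha$. Apply Proposition~\ref{prop:step} to this family, with $\epsilon=\theta_1$, once for each $X\in\mathcal X$ and each small $t$. The new gates have length $O(t^{-\alpha-2\beta/3})$ and satisfy
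$$
|\gamma|_l=O\big(t^{-\frac{l}{5L}-\frac{2l}{3L}}\big)=O\big(t^{-\frac{13l}{15L}}\big)=o\big(t^{-\frac l{L+1}}\big),
$$
because $L\geq K\geq9$. They thus form a family of type $(L+1,\alpha+2\beta/3)$.

Taking $\alpha=1/3$, we get families of type $(L,1)$ for all $L\geq L_*$. Any $\alpha\in(0,1)$ can therefore be used from some $L$ on. The iteration $\beta\mapsto\alpha+2\beta/3$ converges to $3\alpha$, so there are families of type $(L,4\alpha)$ for all large $L$. Finally, apply Proposition~\ref{prop:step} to such a family, with the given $X$ and $\epsilon$, at order $\max\{k,K\}$. The resulting word has length $O(t^{-\alpha-8\alpha/3})$ in $S$, and it suffices to take $4\alpha\le\eta$.
\end{proof}

\section{Approximation of compact families}\label{sec:compact}

Throughout this section, $S$ is a finite set that meets each of the sets $O_i$ constructed above. In particular, $S$ contains a contracting tuple $h$. We prove the following:

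\begin{theorem}\label{thm:compact}
For any compact $\mathcal K\subseteq\Diff$, any $k\in\N$, and any $\eta>0$, we have $\ell_S(\mathcal K,k,\epsilon)=O(\epsilon^{-\eta})$.
\end{theorem}

We first treat diffeomorphisms near the identity.

\begin{lemma}\label{lem:newton}
For any $k\in\N$ and $\eta>0$, there exist $r\geq k$ and $\delta_0>0$ such that, if $|f|_r\le\delta\le\delta_0$, then $|f\gamma^{-1}|_k\le\delta^{3/2}$ for some $\gamma\in S[\delta^{-\eta}]$.
\end{lemma}

\begin{proof}
Let $\beta:=\min\{1/(4a_k),\eta/3\}$. Choose $r\geq k+3$ with $\mu_r\le\Lambda^{-1/\beta}$, and let $j:=\lceil\beta\log_\Lambda(1/\delta)\rceil$. For small $\delta$, we have $\Lambda^{a_kj}\le C\delta^{-1/4}$ and $\delta^A\le\mu_r^j\delta\le\delta^2$, with $A$ independent of $\delta$.

Let $\theta:=\theta(r,H)$, where $H:=\max_i\|h_i^{\pm1}\|_{r+1}$. Apply Theorem~\ref{thm:small}, at order $r$, to the members of a finite subset of the unit $\rC^r$-ball that is $\theta/2$-dense for $\|\cdot\|_0$. It follows that $S[\tau^{-\eta/(3A)}]$ contains an $(r,\theta)$-net at scale $\tau$, for every small $\tau$. Hence, $S[\delta^{-\eta/3}]$ contains such nets at all the scales $\mu_r^i\delta$, for $0\le i<j$.

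Proposition~\ref{prop:correct} with $Y=v(f)$ now gives a word $\gamma$ in $S$, of length at most $2j\Lambda^j\delta^{-\eta/3}\le\delta^{-\eta}$, with $\|v(\gamma)-v(f)\|_k\le C\delta^{7/4}$. Since $f\gamma^{-1}-\id=(f-\gamma)\circ\gamma^{-1}$, we get $|f\gamma^{-1}|_k\le C\delta^{7/4}\le\delta^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $J\in\N$ and $A:=(3/2)^J$. Apply Lemma~\ref{lem:newton} $J$ times in succession, with exponent $1/(2A)$ in place of $\eta$, choosing the orders of regularity backwards from $k+1$. If the initial size is $\delta$, each of the $J$ words has length at most $\delta^{-1/2}$. We thus find $r$ such that, for small $\delta$, every $f$ with $|f|_r\le\delta$ admits $\gamma\in S[1/\delta]$ with $d_{k+1}(f,\gamma)\le C\delta^A$.

Now let $f=E(X)$, where $X$ ranges over a $\rC^\infty$-bounded set with $\|X\|_1\le c_0$. For $N\in\N$, write $f=f_N\cdots f_1$, where $f_i:=E(\frac iNX)E(\frac{i-1}NX)^{-1}$. Then $|f_i|_r\le C/N$. For large $N$, there are therefore $\gamma_i\in S[N]$ with $d_{k+1}(f_i,\gamma_i)\le CN^{-A}$. By Lemma~\ref{lem:calc}(2), the word $\gamma_N\cdots\gamma_1\in S[N^2]$ lies within $CN^{1-A}$ of $f$ in $d_k$. Accuracy $\epsilon$ is thus achieved with length $O(\epsilon^{-2/(A-1)})$. As $A$ is arbitrarily large, the theorem holds for such families, for every $k$.

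Since $\Diff$ is connected and $\mathcal K$ is compact, each element of $\mathcal K$ is a product of a bounded number of maps from one such family. Approximating the factors in $d_{k+1}$ completes the proof.
\end{proof}

\section{The two generators}\label{sec:two}

To obtain pairs in Theorem~\ref{thm:B}, we need two flows on an arbitrary $M$. For homogeneous spaces, they are provided by~\cite{JCb}.

\begin{proposition}\label{prop:two}
There exist $V,W\in\Vect$ whose flows generate a dense subgroup of $\Diff$.
\end{proposition}

\begin{proof}
Given $V$ and $W$, let $\mathcal H$ be the closure of the group generated by their flows, and let $\mathfrak h$ be the set of vector fields whose flows lie in $\mathcal H$. By the Trotter and commutator formulas, which follow from Lemma~\ref{lem:calc}, $\mathfrak h$ is a closed Lie subalgebra. It is invariant under $\mathcal H$. Since $\Diff$ is simple~\cite{Thurston}, it is generated by flows, so it suffices to arrange that $\mathfrak h=\Vect$. On the circle, $V=\partial_y$ and $W=(\cos y+\cos2y)\partial_y$ generate all trigonometric vector fields. We assume below that $n\geq2$.

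\xc{Construction.}
Let $\varphi$ be a Morse function with a single local minimum $z_0$. Choose Morse charts $U_z$ at the critical points $z$, with disjoint closures, in which $\varphi=\varphi(z)-\sum_i\varepsilon_iy_i^2$ with $\varepsilon_i=\pm1$. Order the coordinates so that $\varepsilon_1=1$ if $z\neq z_0$. Let $V$ equal $\sum_i\varepsilon_iy_i\partial_i$ on each $U_z$ and satisfy $V\varphi<0$ at all regular points.

Let $\mathcal O$ be the orbit of $V$ that contains the positive $y_1$-axis at $z_0$. Take a flow box at a point of $\mathcal O$, disjoint from the $U_z$, in which $V=\partial_1$. Choose balls $B\Subset B'$ centered at this point, and $T>0$, such that $B'$ and its translates $e^{\pm TV}(B')$ are pairwise disjoint subsets of the box.

The Lie algebra of polynomial vector fields on $\R^n$ has a finite generating set $P_1,\ldots,P_N$, e.g., the monomial fields of degree at most three. For a polynomial field $Q$ with first component $Q^1$,
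$$[e^{ly_1}\partial_2,e^{-ly_1}Q]=\partial_2Q-lQ^1\partial_2.$$
Integrating in $y_2$, starting with $Q^1$, we find a polynomial field $Q=Q_l$ for which this equals $P_l$. Let
$$P:=\sum_{l=1}^N\big(e^{ly_1}\partial_2+e^{-ly_1}Q_l\big).$$
The $2N$ summands lie in distinct generalized eigenspaces of $\ad_{\partial_1}$. Hence, the Lie algebra generated by the $\ad_{\partial_1}^iP$, for $i\geq0$, contains all polynomial fields.

Let $W:=W^0+W'+W''$, where the three terms are chosen as follows.
\begin{itemize}
\item $W^0$ is supported in $\bigcup_zU_z$ and equals $\zeta_z\partial_1$ on $U_z$. Here, $\zeta_z(z)=1$, and $\supp\zeta_z$ stays in $U_z$ under the flow of $V$ up to time $T$.
\item $W'$ is supported in $B'$ and equals $P$ on $B$.
\item $W''$ is supported in $e^{-TV}(B)$, and $Z_1:=[P,e^{TV}_*W'']\neq0$.
\end{itemize}

\xc{A field with small support.}
Let $\mathfrak a\subseteq\mathfrak h$ be the Lie algebra generated by the $\ad_V^iW$, for $i\geq0$. Its restriction to $B$ contains all polynomial fields. On each $U_z$, its elements are function multiples of $\partial_1$. By the choice of supports, $[W,e^{TV}_*W]=Z_0+Z_1$, where $Z_0$ is supported in $\bigcup_zU_z$ and is a multiple of $\partial_1$ there.

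Choose $A_1,\ldots,A_4\in\mathfrak a$ that equal $\partial_1$, $y_1\partial_1$, $\partial_2$, $y_2\partial_2$ on $B$, and let
$$\Omega:=\sum_{\pi\in\mathfrak S_4}\operatorname{sgn}(\pi)\ad_{A_{\pi(1)}}\cdots\ad_{A_{\pi(4)}}.$$
Then $\Omega Z_0=0$, by the classical standard identity for vector fields on a line. Indeed, each term contains four derivatives in $y_1$, whereas a nonzero expression alternating in four functions needs at least $0+1+2+3$. On $B$, the fields $A_1,A_2$ commute with $A_3,A_4$, so $\Omega=2\ad_{\partial_1}\ad_{\partial_2}$ there. Thus, $Z:=\Omega(Z_0+Z_1)=2\partial_1\partial_2Z_1$ is a nonzero element of $\mathfrak h$ with compact support in $B$.

\xc{Conclusion.}
By polynomial approximation on $B$, the algebra $\mathfrak h$ contains the ideal of $\Vect$ generated by $Z$. On a small flow box $O$ of $Z$, every element of $\Vect$ agrees with some bracket $[Z,Y]$. By~\eqref{eq:perfect}, the ideal then contains all fields with compact support in $O$.

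Let $U$ be the union of all open sets whose compactly supported fields lie in $\mathfrak h$. It is $\mathcal H$-invariant and meets $B$. Since all constant fields on $B$ extend to elements of $\mathfrak h$, we have $B\subseteq U$. The flow of $V$ then gives $\mathcal O\subseteq U$, and the flow of $W$ gives $z_0\in U$.

Suppose that $U\neq M$, and let $z$ minimize $\varphi$ on the compact invariant set $M\setminus U$. Invariance under $V$ forces $z$ to be critical. Since $z\neq z_0$, the flow of $W$ from $z$ decreases $\varphi$, which is a contradiction. Hence $U=M$, and a partition of unity gives $\mathfrak h=\Vect$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We begin with the rate of approximation.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By density, some finite set $S'$ of words in $S$ meets every $O_i$, and $S'[\ell]\subseteq S[C\ell]$ for all $\ell$. Thus, item~1 follows from Theorem~\ref{thm:compact}. We now prove item~2.

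\xc{Lower bound.}
For small $\delta>0$, take at least $c\delta^{-n}$ disjoint balls of radius $\delta$, with centers $y_a$, in a fixed chart. Let $\Phi$ be a nonzero vector field supported in the unit ball of $\R^n$, with sufficiently small $\rC^r$-norm. For each set $A$ of indices, the map
$$y\mapsto y+\delta^r\sum_{a\in A}\Phi\big((y-y_a)/\delta\big)$$
belongs to $\mathcal B_r(R)$. Distinct maps of this form are at $d_k$-distance at least $c'\delta^{r-k}$. If $c'\delta^{r-k}=3\epsilon$, they require distinct approximating words. So $\ell:=\ell_S(\mathcal B_r(R),k,\epsilon)$ satisfies $(2|S|+1)^\ell\geq2^{c\delta^{-n}}$, as required. This is the usual entropy argument~\cite{KT}.

\xc{Upper bound.}
We approximate each $f\in\mathcal B_r(R)$ by a product of elements of one compact set, and then apply item~1 to the factors. Since $r\geq2$, the set $\mathcal B_r(R)$ is totally bounded for $d_1$. We can thus write $f=E(X)f_0$, where $f_0$ belongs to a fixed finite subset of $\Diff$, $\|X\|_1$ is as small as we wish, and $\|X\|_r\le C$. The standard smoothing operators~\cite[Appendix~A]{Hormander}, at frequencies $2^i$, give vector fields $X_i$ with $\|X_i\|_1\le C\|X\|_1$ and
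$$
\|X_i\|_{l+1}\le C_l2^{il},\qquad\|X_{i+1}-X_i\|_l\le C_l2^{i(l-2)},\qquad\|X-X_i\|_k\le C2^{-i(r-k)},
$$
for all $l\geq0$. Let $i_0$ be a large constant. For small $\epsilon$, choose $I>i_0$ with $N:=2^I\asymp\epsilon^{-1/(r-k)}$ such that $F:=E(X_I)f_0$ satisfies $d_k(f,F)\le\epsilon/2$.

For $i_0\le i<I$, take a partition of unity by $O(2^{in})$ functions $\chi$, supported in balls of radius $2^{-i}$ with bounded overlap, such that $\|\chi\|_l\le C_l2^{il}$. Pass from $X_i$ to $X_{i+1}$ by adding the fields $\chi\cdot(X_{i+1}-X_i)$ one at a time. Two consecutive fields $Y,Y'$ in this chain are $\rC^1$-small and satisfy
$$\|Y\|_{l+1},\|Y'\|_{l+1}\le C_l2^{il}\quad\mbox{and}\quad\|Y'-Y\|_l\le C_l2^{i(l-2)}.$$
By the chain and Leibniz rules, $d_l(E(Y'),E(Y))\le C_l2^{i(l-2)}$. Let $g:=E(Y')E(Y)^{-1}$. By~\eqref{eq:comp}, $d_l(g,\id)\le C_l2^{i(l-2)}$. Moreover, $g$ is supported in a ball of radius $C2^{-i}$, with center $x$, say. These constants do not depend on $i_0$.

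Write $g=b_x^{\,i-i_0}\,\tilde g\,b_x^{\,i_0-i}$, with $b_x$ as in Section~\ref{sec:small}. For $i_0$ large, $\tilde g$ is supported in the ball of radius $\iota$ about $x$, where $\tilde g(y)=2^{i-i_0}g(2^{i_0-i}y)$ in normal coordinates. The $l$th derivatives of $\tilde g-\id$ are thus at most $C_l2^{i_0(l-1)-i}$. So the maps $\tilde g$ are $\rC^1$-close to $\id$ and bounded in every $\rC^l$.

It follows that all the maps $\tilde g$, $b_x^{\pm1}$, $E(X_{i_0})$, and $f_0$ lie in a compact set $\mathcal K\subseteq\Diff$ that is independent of $f$ and $\epsilon$. Multiplying along the chain, we obtain
$$F=g_1\cdots g_J,\quad\mbox{with } g_a\in\mathcal K\mbox{ and } J\le CN^n\log N.$$
Each tail $g_a\cdots g_J$ other than $f_0$ is a product of $O(\log N)$ elements of $\mathcal K$ and one map $E(Y)f_0$, with $Y$ in the chain. By Lemma~\ref{lem:calc}(5) and~\eqref{eq:comp}, the tails and their inverses have $\rC^{k+3}$-norm at most $N^C$. The same is then true of $P_a:=g_1\cdots g_{a-1}=F(g_a\cdots g_J)^{-1}$.

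Given $A>0$, item~1 provides words $\gamma_a\in S[CN^\eta]$ of the form $\gamma_a=\xi_ag_a$, with $|\xi_a|_{k+1}\le N^{-A}$. We have
$$\gamma_1\cdots\gamma_J=(P_1\xi_1P_1^{-1})\cdots(P_J\xi_JP_J^{-1})\,F.$$
For large $A$, items~4 and~1 of Lemma~\ref{lem:calc}, together with~\eqref{eq:comp}, give $d_k(\gamma_1\cdots\gamma_J,F)\le N^{C-A}$, where $C$ does not depend on $A$. Fix $A$ so large that this is at most $\epsilon/2$. The word $\gamma_1\cdots\gamma_J$ is then within $\epsilon$ of $f$, and its length is $O(N^{n+\eta}\log N)$. Since $\eta>0$ is arbitrary, the upper bound follows.
\end{proof}

The two remaining results are proved together.

\begin{proof}[Proofs of Theorem~\ref{thm:B} and Corollary~\ref{cor:C}]
Let $L_*$ and $O_1,\ldots,O_q$ be as in Section~\ref{sec:small}. A dense subgroup meets every $O_i$. Conversely, a subgroup that meets every $O_i$ has a finite subset that does so, and hence is dense by Theorem~\ref{thm:compact}. Word maps are continuous for the $\rC^{L_*}$-topology, so the topologically generating $\nu$-tuples form a $\rC^{L_*}$-open set.

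Now suppose that the flows of $W_1,\ldots,W_\nu$ generate a dense subgroup. Then each $O_i$ contains a finite product of maps $e^{tW_a}$. For every sufficiently small $\Delta$, these $q$ products remain in the respective sets $O_i$ when all their times are rounded to multiples of $\Delta$. Hence, $e^{\Delta W_1},\ldots,e^{\Delta W_\nu}$ topologically generate $\Diff$. A word of length $\ell$ in these maps is the flow of~\eqref{eq:control} at time $\ell\Delta$, for a control of the stated form. Corollary~\ref{cor:C} thus follows from Theorem~\ref{thm:A}.

Finally, apply this to the vector fields of Proposition~\ref{prop:two}. For all small $\Delta>0$, the tuple $(e^{\Delta V},e^{\Delta W},\id,\ldots,\id)$ topologically generates $\Diff$, which completes the proof of Theorem~\ref{thm:B}.
\end{proof}

\end{document}
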